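\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{defi}{Definition}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\NR}{\mathcal{N}}
\newcommand{\lin}{\mathrm{lin}}

\title{Soliton resolution for the plate equation with mass term\\ and generic nonlinearity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study large solutions to the plate equation $u_{tt}+\Delta^2u+u=f(x,u)$ on $\R^n$. The nonlinearity is smooth, and it is either localized in $x$, with $n\geq1$, or periodic in $x$ and at least cubic in $u$, with $n\geq3$. We prove that, after a generic and arbitrarily small $\mathcal C^\infty$ perturbation of $f$, every global solution which is bounded in the energy space and in $L^\infty$ converges to a stationary solution in $L^q$, for $2<q<\infty$. No smallness, symmetry, sign or spectral condition is assumed. For $n\geq9$ the solution is the sum of the stationary solution, a free wave and an error which vanishes in the energy norm. For localized nonlinearities the error vanishes in $\dot H^2$ in every dimension, and analogous results hold for the Klein--Gordon equation. The main step is to show that, for generic $f$, a solution which does not radiate is stationary.
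\medskip

\noindent\textbf{AMS Classification (2020)} 35L76; 35B40; 35B41; 35L71.
\end{abstract}

\section{Introduction}

This paper concerns the Cauchy problem for the semilinear evolution equation with mass
\begin{equation}\label{main}
\begin{cases}
u_{tt}+(-\Delta)^\sigma u+u=f(x,u), & (t,x)\in(0,\infty)\times\R^n,\\
u(0,x)=u_0(x),\quad u_t(0,x)=u_1(x), & x\in\R^n,
\end{cases}
\end{equation}
where $u$ and $f$ are real-valued. Our main interest is $\sigma=2$, which describes a beam ($n=1$) or a plate ($n=2$) on a nonlinear elastic foundation. The value $\sigma=1$ gives the Klein--Gordon equation. There is no damping, and the energy
\begin{equation}\label{energy}
\int_{\R^n}\Big(\frac12|u_t|^2+\frac12|(-\Delta)^{\sigma/2}u|^2+\frac12|u|^2-\int_0^uf(x,v)\,dv\Big)dx
\end{equation}
is conserved.

For the plate equation with a power nonlinearity, much is known in the regimes where solutions behave like linear ones. Levandosky \cite{Lev1} proved small data scattering. Arias Junior, Aslan, Lagioia and Ebert \cite{AALE} obtained $L^p-L^q$ estimates off the dual line, and deduced the decay of the $L^q$ norms for small integrable data. Pausader \cite{Pau1,Pau2} proved large data scattering for defocusing powers between the mass-critical and the energy-critical ones when $n\geq2$. The preprint \cite{MW} addresses $n=1$ and focusing powers below the ground state. In general, however, \eqref{main} has nontrivial stationary solutions, and large solutions do not decay.

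The soliton resolution conjecture predicts that a bounded global solution splits into solitary waves and radiation. Outside integrable models, it is known mainly for scale-invariant equations without mass, such as the radial energy-critical wave equation \cite{DKM,JL}. For the Klein--Gordon equation it is known for radial solutions in the presence of damping \cite{BRS}. Tao \cite{Tao} proved that bounded solutions to high-dimensional Schr\"odinger equations split into radiation and a part which approaches a compact set modulo translations; see \cite{Roy} for fourth-order equations. The difficulty is to identify that set. With a mass term it might contain time-periodic solutions (breathers), quasi-periodic ones or chaotic ones, and no monotonicity formula is known to exclude them.

One expects such solutions to be exceptional, because nonlinear oscillations emit radiation. This has been proved in perturbative regimes: near a given periodic or quasi-periodic solution by Sigal \cite{Sig}, and for small solutions in \cite{SW,BC,GGSZ}. Komech conjectured that, for a \emph{generic} Hamiltonian equation without continuous symmetries, every finite energy solution converges locally to a stationary one; see the survey \cite{KK}. The known large data results of this kind concern models with a special structure, such as a nonlinearity acting through finitely many points or through a mean field.

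Our goal is to prove such a statement for all bounded solutions to \eqref{main}, with genericity understood in the sense of Baire in the $\mathcal C^\infty$ topology. We are not aware of an earlier result of this type for the plate or the Klein--Gordon equation.

As in \cite{DKM,KK,Tao}, the problem is reduced to the study of solutions which do not radiate. The new point is the way these are excluded. Near a point $x_0$ we add to $f$ a very small multiple of $\cos(\lambda u)$, with $\lambda$ large. If $u_t(0,x_0)\neq0$, this term emits a wave of time frequency $\lambda|u_t(0,x_0)|$, whose size is a fixed negative power of $\lambda$. At that frequency the original smooth nonlinearity produces only two things: a term smaller than any power of $\lambda$, and a response to the emitted wave, which is weaker than the wave itself. Hence the emission cannot be cancelled. The argument needs no information on the dynamics of $u$, so it treats all non-radiating solutions at once.

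\medskip
The paper is organized as follows:
\begin{itemize}
\item In Section \ref{S2} we state the resolution theorem (Theorem \ref{T1}) and the rigidity theorem on which it rests (Theorem \ref{T2}).
\item In Sections \ref{S3} and \ref{S4} we derive linear estimates and apply them to non-radiating solutions.
\item In Section \ref{S5} we prove Theorem \ref{T2}, and in Section \ref{S6} we deduce Theorem \ref{T1}. Auxiliary results are collected in the Appendix.
\end{itemize}

\noindent\textbf{Notations:}
\begin{itemize}
\item $a\lesssim b$ stands for $a\leq Cb$, and $a\simeq b$ for $a\lesssim b\lesssim a$. We write $\langle x\rangle=(1+|x|^2)^{1/2}$ and $(a,b)=\int a\bar b\,dx$. For a Banach space $B$ we abbreviate $L^p(\R,B)$ to $L^pB$.
\item $\omega(\xi)=\omega(|\xi|)=(1+|\xi|^{2\sigma})^{1/2}$ and $\Lambda=\omega(D)$. To a solution $u$ we associate $w=u_t-i\Lambda u$ and $F=f(x,u)$, so that
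\begin{equation}\label{weq}
w_t=-i\Lambda w+F.
\end{equation}
\item $\chi\in\mathcal C_c^\infty((-2,2))$ is even, $0\leq\chi\leq1$, and $\chi=1$ on $[-1,1]$. The frequency cut-offs in space and in time are $S_M=\chi(|D_x|/M)$ and $T_\mu=\chi(D_t/\mu)$.
\item A \emph{symbol} is a function $m$ with $|\partial^\beta m(\xi)|\leq C_\beta\langle\xi\rangle^{-|\beta|}$ for all $\beta$.
\item $\mathcal S_0$ is the space of functions with Fourier transform in $\mathcal C_c^\infty(\R^n\setminus\{0\})$. It is dense in $L^2$.
\end{itemize}

\section{Main results}\label{S2}

We consider two classes of nonlinearities $f\in\mathcal C^\infty(\R^n\times\R)$.
\begin{itemize}
\item[(L)] \emph{Localized case.} Here $\sigma\in\{1,2\}$, $n\geq1$, $f(x,0)=0$, and $f$ and all its derivatives decay faster than any power of $|x|$, locally uniformly in $u$. We set $\Gamma=\{0\}$ and $\rho(x)=\langle x\rangle$.
\item[(P)] \emph{Periodic case.} Here $\sigma=2$, $n\geq3$, $f$ is $\Z^n$-periodic in $x$, and $f(x,u)=O(|u|^3)$ as $u\to0$. We set $\Gamma=\Z^n$ and $\rho(x)=1$.
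\end{itemize}
The class (P) contains nonlinearities independent of $x$, such as $\pm u^3$ and $u^4$. In both cases the quantities
\[
|f|_{k,R}=\sup\big\{\rho(x)^k|\partial^\beta_{x,u}f(x,u)|:\ x\in\R^n,\ |u|\leq R,\ |\beta|\leq k\big\}
\]
are finite. Let $\G$ be the space of smooth real functions $g(x,u)$ which are $\Gamma$-periodic in $x$, vanish to infinite order at $u=0$, and satisfy
\[
\|g\|_k=\sup_{x,\,u,\,|\beta|\leq k}\rho(x)^k\langle u\rangle^k|\partial^\beta_{x,u}g(x,u)|<\infty\qquad\text{for all }k.
\]
It is a separable Fr\'echet space. A subset is \emph{residual} if it contains a countable intersection of open dense sets; it is then dense. Adding $g\in\G$ to $f$ preserves the class of $f$, its Taylor series at $u=0$ and its growth as $|u|\to\infty$.

\begin{defi}
A solution to the equation in \eqref{main} on an interval $I$ is \emph{bounded}, with bound $E$, if $(u,u_t)\in\mathcal C(I,H^\sigma\times L^2)$ and
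\[
\|w(t)\|_{L^2}\leq E,\qquad\|u(t)\|_{L^\infty}\leq E\qquad\text{for all }t\in I.
\]
A \emph{stationary solution} is a bounded solution independent of $t$.
\end{defi}

If $n<2\sigma$, in particular for beams and plates, this is just boundedness in the energy space.

\subsection{Long-time behaviour of bounded solutions}

\begin{theorem}\label{T1}
Let $f_0$ satisfy (L) or (P). There is a residual set $\G_*\subset\G$ with the following property. Let $f=f_0+g$ with $g\in\G_*$, and let $u$ be any bounded solution to \eqref{main} on $[0,\infty)$. Then there are a stationary solution $Q$ and a finite energy solution $u^{\lin}$ to $u_{tt}+(-\Delta)^\sigma u+u=0$ such that, as $t\to\infty$:
\begin{itemize}
\item[(i)] $\|u(t)-Q\|_{L^q}\to0$ for all $2<q<\infty$;
\item[(ii)] in case (L), and in case (P) with $n\geq5$,
\[
\|u(t)-Q-u^{\lin}(t)\|_{\dot H^s}\to0\qquad\text{for all }0<s\leq\sigma;
\]
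\item[(iii)] if $n>4\sigma$,
\[
\|u(t)-Q-u^{\lin}(t)\|_{H^\sigma}+\|u_t(t)-u^{\lin}_t(t)\|_{L^2}\to0.
\]
\end{itemize}
\end{theorem}

The set $\G_*$ does not depend on the solution or on its size. When the energy is coercive, no hypothesis on the solution is left.

\begin{cor}\label{C1}
Let $\sigma=2$, $n\leq3$ and $f=f_0+g$ with $g\in\G_*$.
\begin{itemize}
\item[(a)] Assume (L) and $\int_0^uf_0(x,v)\,dv\leq a(x)$ for some $a\in L^1$. Then for every $(u_0,u_1)\in H^2\times L^2$ the solution is global and satisfies (i) and (ii).
\item[(b)] Assume (P) with $n=3$ and $f_0=\pm u^3$, and let $\|g\|_1\leq1/4$. Then $\|u(t)\|_{L^q}\to0$ for $2<q<\infty$. This holds for all data in $H^2\times L^2$ if the sign is negative, and for all small data if it is positive.
\end{itemize}
\end{cor}

Part (b) complements the decay results of \cite{AALE}, since the data need not be integrable. Note that $3<1+8/n$ here, so the power lies below the range of the scattering theory in the energy space.

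\begin{remark}
Genericity cannot be dropped in either class. In case (L), take $f=V(x)u$ such that $\Lambda^2-V$ has an eigenvalue $\theta^2\in(0,1)$ with eigenfunction $\phi$. Then $\cos(\theta t)\phi$ does not converge. In case (P), the equation with $n=3$ and $f=u^3$ has travelling waves \cite{Lev2}. A generic periodic perturbation destroys them, which explains why only one profile appears in Theorem \ref{T1}.
\end{remark}

\begin{remark}
Two questions are not settled here. First, the theorem does not decide the behaviour for an individual nonlinearity, such as an exact power. Second, for $n\leq4\sigma$ we do not obtain convergence in the energy norm. In the setting of (ii), the only possible loss is a wave whose frequency tends to zero. The condition $n>4\sigma$ is the counterpart of the condition $n\geq5$ in \cite{Tao}.
\end{remark}

\subsection{Rigidity of non-radiating solutions}

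\begin{defi}
A bounded solution on $\R$ is \emph{non-radiating} if $e^{it\Lambda}w(t)\rightharpoonup0$ in $L^2$ as $t\to\pm\infty$. The set of non-radiating solutions with bound $E$ is denoted by $\NR_E(f)$.
\end{defi}

\begin{theorem}\label{T2}
Let $f_0$ satisfy (L) or (P). For $g$ in a residual subset of $\G$, every non-radiating solution to the equation with $f=f_0+g$ is stationary.
\end{theorem}

\begin{remark}
By \eqref{todecay} below, a bounded solution whose orbit is precompact in the energy space modulo translations is non-radiating. Thus Theorem \ref{T2} excludes breathers, moving breathers, and quasi-periodic or chaotic localized solutions of any size.
\end{remark}

\section{Estimates for the linear problem}\label{S3}

The first two bounds below follow from the stationary phase analysis used in \cite[Section 3]{AALE}.

\begin{lemma}\label{Llin}
Let $m$ be a symbol vanishing for $|\xi|\leq c$, where $c>0$. Then
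\begin{align}
\|S_1e^{-it\Lambda}\|_{L^1\to L^\infty}&\lesssim|t|^{-\frac n{2\sigma}}\log|t|, && |t|\geq2,\label{low}\\
\|m(D)e^{-it\Lambda}\|_{L^1\to L^\infty}&\lesssim|t|^{-\frac n2}, && t\neq0,\ \sigma=2,\label{high}\\
\|\langle x\rangle^{-k}m(D)e^{-it\Lambda}\langle x\rangle^{-k}\|_{L^2\to L^2}&\lesssim\langle t\rangle^{-k}, && k\in\mathbb N.\label{loc}
\end{align}
The constants depend on $m$ only through $c$ and finitely many $C_\beta$.
\end{lemma}

\begin{proof}
Decompose the kernels into dyadic pieces $|\xi|\simeq M$ and put $\xi=M\eta$. The normalized phases are $M^{-2\sigma}(\omega(M\eta)-1)$ for $M\lesssim1$, and $M^{-2}\omega(M\eta)$ for $M\gtrsim c$ and $\sigma=2$. On $|\eta|\simeq1$ they are radial and uniformly smooth, and their first two radial derivatives are bounded below. So their Hessians are uniformly non-singular.

By Lemma \ref{Littman}, the low-frequency pieces are $O(M^n(1+|t|M^{2\sigma})^{-n/2})$, and summation gives \eqref{low}. The high-frequency pieces are $O(|t|^{-n/2})$. For given $(t,x)$, only boundedly many of them satisfy $M|t|\simeq|x|$. Integration by parts shows that the others are $O(M^n(1+|t|M^2)^{-n})$. This gives \eqref{high}.

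For \eqref{loc}, integrate by parts $k$ times in $\int e^{-it\omega}m\,\hat a\,\overline{\hat b}\,d\xi$ with the vector field $\nabla\omega/|\nabla\omega|^2$. This field is bounded on $|\xi|\geq c$ together with its derivatives, so the integral is $O(\langle t\rangle^{-k}\|\hat a\|_{H^k}\|\hat b\|_{H^k})$.
\end{proof}

Lemma \ref{Littman} also gives
\begin{equation}\label{todecay}
\|e^{-it\Lambda}\psi_0\|_{L^\infty}\to0\quad\text{as }|t|\to\infty,\qquad\psi_0\in\mathcal S_0.
\end{equation}
To treat the two cases together, we introduce three spaces of functions on $\R^n$:
\[
\begin{array}{llll}
X=\langle x\rangle^{2}L^2, & Y=\langle x\rangle^{-2}L^2, & Z=\langle x\rangle^{-4}L^\infty & \text{in case (L)},\\[2pt]
X=L^{12}+L^2, & Y=L^{12/11}\cap L^2, & Z=L^{6/5}\cap L^\infty & \text{in case (P)}.
\end{array}
\]
Then $Y\subset L^2\subset X$, and H\"older's inequality gives
\begin{equation}\label{prod}
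|(a,b)|\lesssim\|a\|_Y\|b\|_X,\qquad\|Vb\|_Y\lesssim\|V\|_Z\|b\|_X.
\end{equation}
Symbols define bounded multipliers on $X$ and $Y$, by Plancherel's theorem in case (L) and by the Mikhlin theorem in case (P). For $m$ as in Lemma \ref{Llin} we have
\begin{equation}\label{decay}
\|m(D)e^{-it\Lambda}\|_{Y\to X}\lesssim\langle t\rangle^{-5/4}.
\end{equation}
In case (L) this follows from \eqref{loc}. In case (P) we use the $L^2$ bound for $|t|\leq1$. For $|t|\geq1$ we interpolate it with \eqref{high}, which gives the rate $5n/12\geq5/4$.

For $\mu\geq1$, $k\geq2$ and $B=Y$ or $B=L^2$, we also have
\begin{equation}\label{bern}
\|(1-S_\mu)\Phi\|_Y\lesssim\mu^{-k}\sum_{|\beta|=k}\|\partial_x^\beta\Phi\|_Y,\qquad
\|(1-T_\mu)\Phi\|_{L^\infty B}\lesssim\mu^{-k}\|\partial_t^k\Phi\|_{L^\infty B}.
\end{equation}
The first bound is a multiplier estimate. The second holds because $(1-\chi(\tau))\tau^{-k}$ has an integrable inverse Fourier transform.

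We shall use these bounds through the following splitting of the nonlinearity.

\begin{lemma}\label{Lsplit}
Let $f$ satisfy (L) or (P), and let $u(t)$ be bounded by $E$ in $L^2$ and in $L^\infty$ for $t\in\R$. Let $\Pi$ stand for $S$ or for $T$. For $1\leq\nu\leq\mu$, write
\begin{equation}\label{split}
f(x,u)=f(x,\Pi_\nu u)+V_\nu(1-\Pi_\nu)u,\qquad V_\nu=\int_0^1\partial_uf\big(x,su+(1-s)\Pi_\nu u\big)\,ds.
\end{equation}
Then, for every $k\geq2$,
\[
\|f(x,u)\|_{L^\infty Y}+\|V_\nu\|_{L^\infty Z}\leq C,\qquad\|(1-\Pi_\mu)f(x,\Pi_\nu u)\|_{L^\infty Y}\leq C(\nu/\mu)^k.
\]
The constant depends only on $n$, $k$, $E$ and a bound for $|f|_{k',R}$, where $k'=k'(n,k)$ and $R=R(n,E)$.
\end{lemma}

\begin{proof}
Let $\partial$ denote space derivatives if $\Pi=S$ and the time derivative if $\Pi=T$. Then $\partial^\beta\Pi_\nu u=O(\nu^{|\beta|})$ in $L^2\cap L^\infty$, uniformly in $t$. By the chain rule, $\partial^\beta[f(x,\Pi_\nu u)]=O(\nu^{|\beta|})$ in $Y$. Indeed, in case (L) each term contains a rapidly decaying derivative of $f$. In case (P) we have $f=u^3\tilde f(x,u)$ with $\tilde f$ smooth, so each term contains at least three factors in $L^2\cap L^\infty$. Now apply \eqref{bern}. The bounds for $f(x,u)$ and $V_\nu$ hold for the same reasons, since $\partial_uf=O(u^2)$ in case (P).
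\end{proof}

\section{Estimates for non-radiating solutions}\label{S4}

\subsection{Compactness}

Let $u$ be a bounded solution, let $\psi_0\in\mathcal S_0$, and put $\psi(t)=e^{-it\Lambda}\psi_0$. By \eqref{weq}, \eqref{prod} and \eqref{decay},
\begin{equation}\label{cook}
\frac d{dt}(w,\psi)=(F,\psi),\qquad|(F(t),\psi(t))|\leq C\langle t\rangle^{-5/4}.
\end{equation}
Hence, if $u$ is bounded on $[0,\infty)$, then $e^{it\Lambda}w(t)$ has a weak limit $w_+\in L^2$ as $t\to\infty$. Moreover, a bounded solution on $\R$ is non-radiating if, and only if,
\begin{equation}\label{NR}
(w(0),\psi_0)=\int_{-\infty}^0(F,\psi)\,dt=-\int_0^\infty(F,\psi)\,dt\qquad\text{for all }\psi_0\in\mathcal S_0.
\end{equation}

\begin{lemma}\label{Lcomp}
Let $f=f_0+g$ with $g\in\G$. Assume one of the following:
\begin{itemize}
\item[(a)] $u_j\in\NR_E(f_0+g_j)$, where $g_j\to g$ in $\G$;
\item[(b)] $u_j(t,x)=u(t+t_j,x+\gamma_j)$, where $u$ is a solution on $[0,\infty)$ with bound $E$, $t_j\to\infty$ and $\gamma_j\in\Gamma$.
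\end{itemize}
Then a subsequence of $u_j$ converges in $L^2_{\mathrm{loc}}(\R^n)$, locally uniformly in $t$, to an element of $\NR_E(f)$.
\end{lemma}

\begin{proof}
The theorems of Rellich and Arzel\`a--Ascoli give a convergent subsequence. Along it, $F_j(t)$ converges weakly in $L^2$ for each $t$. So does $w_j(t)$, which is bounded in $L^2$ and uniformly Lipschitz in time with values in $H^{-\sigma}$. The limit is a solution on $\R$ with bound $E$; its continuity in the energy space follows from Duhamel's formula.

The bound in \eqref{cook} is uniform in $j$. In case (a) we can therefore pass to the limit in \eqref{NR} by dominated convergence. In case (b), put $\psi^j=e^{it_j\Lambda}\psi_0(\cdot-\gamma_j)$. Then
\[
(w_j(0),\psi_0)=(w(0),\psi^j)+\int_{-t_j}^0(F_j,\psi)\,dt=(w_+,\psi^j)-\int_0^\infty(F_j,\psi)\,dt.
\]
Since $\psi^j\rightharpoonup0$ by \eqref{todecay}, the limit again satisfies \eqref{NR}.
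\end{proof}

\subsection{Estimates for high frequencies}

\begin{lemma}\label{Lsmooth}
There is $\mu_0\geq1$ such that the following holds. Let $u\in\NR_E(f)$, and let $J$ be a Fourier multiplier in $x$ given by a symbol. For $\mu\geq\mu_0$,
\begin{align}
\|(1-S_\mu)u\|_{L^\infty X}&\lesssim\mu^{-1}\|(1-S_\mu)F\|_{L^\infty Y},\label{sx}\\
\|J(1-T_\mu)u\|_{L^\infty X}&\lesssim\mu^{-1}\|J(1-T_\mu)F\|_{L^\infty Y}.\label{st}
\end{align}
The constants and $\mu_0$ depend only on $n$ and $\sigma$.
\end{lemma}

\begin{proof}
For $M\geq1$, the functions $m_M=M^\sigma\omega^{-1}(1-\chi(2|\xi|/M))$ satisfy uniform symbol bounds and vanish for $|\xi|\leq1/2$. Since $u$ is non-radiating, Duhamel's formula from $-\infty$ gives
\begin{equation}\label{duh}
(1-S_M)u(t)=M^{-\sigma}\int_0^\infty m_M(D)\sin(s\Lambda)(1-S_M)F(t-s)\,ds.
\end{equation}
By \eqref{decay} the integral converges absolutely in $X$, and \eqref{sx} follows.

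Put $v=J(1-T_\mu)u$, $\Phi=J(1-T_\mu)F$ and $M=(c\mu)^{1/\sigma}$, with $c>0$ to be chosen. Applying $J(1-T_\mu)$ to \eqref{duh}, we get $\|(1-S_M)v\|_{L^\infty X}\lesssim(c\mu)^{-1}\|\Phi\|_{L^\infty Y}$. The remaining part $v_0=S_Mv$ satisfies $v_0=(1-T_{\mu/2})v_0$ and $\partial_t^2v_0=S_M\Phi-\Lambda^2v_0$. By \eqref{bern},
\[
\|v_0\|_{L^\infty L^2}\leq C\mu^{-2}\Big(\|\Phi\|_{L^\infty L^2}+\big(1+(2M)^{2\sigma}\big)\|v_0\|_{L^\infty L^2}\Big).
\]
The last term is absorbed if $c$ is small and $\mu_0$ is large. This proves \eqref{st}.
\end{proof}

\begin{prop}\label{Preg}
For every $\ell$ and $E$ there are $k$ and $R$ such that each $u\in\NR_E(f)$ satisfies
\begin{equation}\label{reg}
|\partial_t^i\partial_x^\beta u(t,x)|\leq C\rho(x)^2,\qquad i\leq2,\quad|\beta|\leq\ell.
\end{equation}
In case (P) we also have $\|\partial_x^\beta u\|_{L^\infty L^{12/5}}\leq C$ for $|\beta|\leq\ell$. The constant depends only on $n$, $\ell$, $E$ and a bound for $|f|_{k,R}$.
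\end{prop}

\begin{proof}
The function $a(\mu)=\|(1-S_\mu)u\|_{L^\infty X}$ is bounded. By \eqref{sx}, \eqref{prod} and Lemma \ref{Lsplit} with $\Pi=S$,
\[
a(\mu)\leq C\mu^{-1}\big(a(\nu)+(\nu/\mu)^{4j^2}\big),\qquad\mu_0\leq\nu\leq\mu,
\]
for any fixed $j$. Lemma \ref{Liter} gives $a(\mu)\lesssim\mu^{-j}$. By Bernstein's inequality,
\[
|\partial_x^\beta(S_{2M}-S_M)u(t,x)|\lesssim M^{\frac n2+|\beta|-j}\rho(x)^2,\qquad M\geq1.
\]
For $j$ large, summation over dyadic $M$ gives \eqref{reg} for $i=0$ and $|\beta|\leq\ell+2\sigma$. The equation then gives the case $i=2$, and interpolation in $t$ gives $i=1$. In case (P), we interpolate the last display with the bound $O(M^{|\beta|})$ in $L^2$ before summing. This gives the estimate in $L^{12/5}$.
\end{proof}

\section{Proof of Theorem \ref{T2}}\label{S5}

For $x_0\in\R^n$ and $0<\delta\leq E$, let $\mathcal O(x_0,\delta,E)$ be the set of $g\in\G$ for which no $u\in\NR_E(f_0+g)$ satisfies
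\begin{equation}\label{moving}
|u(0,x_0)|\geq\delta\qquad\text{and}\qquad|u_t(0,x_0)|\geq\delta.
\end{equation}

\begin{prop}\label{Pmain}
The set $\mathcal O(x_0,\delta,E)$ is open and dense in $\G$.
\end{prop}

Openness follows from Lemma \ref{Lcomp}(a). Indeed, by Proposition \ref{Preg} the convergence there holds in $\mathcal C^1_{\mathrm{loc}}(\R^{1+n})$, so \eqref{moving} passes to the limit. The rest of this section proves density.

\subsection{The perturbation}

Both classes are invariant under translations, so we may take $x_0=0$. Fix $g_1\in\G$ and an integer $k_1$, and put $f_1=f_0+g_1$. We must find elements of $\mathcal O(0,\delta,E)$ arbitrarily close to $g_1$ in the seminorm $\|\cdot\|_{k_1}$. We may assume that $k_1$ exceeds the integer $k$ given by Proposition \ref{Preg} for $\ell=2n$.

Choose $\zeta\in\mathcal C_c^\infty(\R)$ with $\zeta(u)=0$ for $|u|\leq\delta/2$ and $\zeta(u)=1$ for $\delta\leq|u|\leq E$. Choose a smooth $\kappa\geq0$, supported in the unit ball of $\R^n$, with $\int\kappa=1$. For large $\lambda$, set
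\begin{equation}\label{glambda}
g_\lambda(x,u)=\lambda^{-K}\zeta(u)\cos(\lambda u)\sum_{\gamma\in\Gamma}\lambda^{2n}\kappa\big(\lambda^2(x-\gamma)\big),\qquad K=2n+2k_1+1.
\end{equation}
Then $g_\lambda\in\G$ and $\|g_\lambda\|_{k_1}\lesssim\lambda^{-1}$. It suffices to prove that $g_1+g_\lambda\in\mathcal O(0,\delta,E)$ for all large $\lambda$.

Suppose that $u\in\NR_E(f_1+g_\lambda)$ satisfies \eqref{moving}. In the rest of this section, constants may depend on the objects fixed above, but not on $\lambda$ or $u$. By the choice of $k_1$, Proposition \ref{Preg} holds for $u$ with $\ell=2n$ and with such a constant. Write
\[
F=F_1+G,\qquad F_1=f_1(x,u),\qquad G=g_\lambda(x,u)=G_0+G_\infty,
\]
where $G_0$ is the term $\gamma=0$ in \eqref{glambda}. In case (L), $G_\infty=0$. In case (P), $u(t)$ is uniformly Lipschitz and bounded in $L^2$. So at each time only a bounded number of the balls $|x-\gamma|\leq\lambda^{-2}$ meet the set $\{|u|\geq\delta/2\}$. In both cases,
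\begin{equation}\label{GL1}
\|G\|_{L^\infty L^1}\lesssim\lambda^{-K}.
\end{equation}

\subsection{The test wave}

We introduce the parameters
\[
\omega_0=\lambda|u_t(0,0)|\simeq\lambda,\qquad N=\lambda^{1/\sigma},\qquad L=\lambda^{1/5},\qquad h=L/\lambda.
\]
The test wave will have time frequency $\omega_0$ and space frequency about $N$, and it will be focused at the origin during a time $h$. Define $\psi(t)=e^{-it\Lambda}\psi_0$, where
\[
\widehat{\psi_0}(\xi)=\frac{(2\pi)^n}{|\mathbb S^{n-1}|}\,h\,\chi\big(h(\omega(\xi)-\omega_0)\big)\,\omega'(|\xi|)\,|\xi|^{1-n}.
\]
This function is supported in a shell of radius $\simeq N$ and thickness $\simeq N/L$, and
$|\partial^\beta\widehat{\psi_0}|\lesssim LN^{-n}(L/N)^{|\beta|}$. Thus $\psi_0\in\mathcal S_0$. By Plancherel's theorem, $\|\langle Nx/L\rangle^k\psi_0\|_{L^2}\lesssim L^{1/2}N^{-n/2}$ for every $k$. Since $L\leq N$, we obtain
\begin{equation}\label{psinorm}
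\|\psi_0\|_Y\lesssim L^{\frac12}N^{-\frac n2},\qquad\|\psi_0\|_{L^1}\lesssim L^{\frac{n+1}2}N^{-n}.
\end{equation}
Let $A(y)$ be the mean of $e^{iy\cdot\theta}$ over $\theta\in\mathbb S^{n-1}$. For $|\eta|\leq2$, define $r(\eta)>0$ by $\omega(r(\eta))=\omega_0+\eta/h$. Then $r\simeq N$ and $|r'|+|r''|\lesssim N$. In polar coordinates,
\begin{equation}\label{psi}
\psi(t,x)=e^{-it\omega_0}\int_\R\chi(\eta)\,e^{-it\eta/h}A\big(r(\eta)x\big)\,d\eta.
\end{equation}
Since $u$ does not radiate, \eqref{NR} gives
\begin{equation}\label{balance}
\int_\R(G_0,\psi)\,dt+\int_\R(G_\infty,\psi)\,dt+\int_\R(F_1,\psi)\,dt=0.
\end{equation}
We show that the first term dominates the other two.

\subsection{Estimates for the emitted wave}

\begin{lemma}\label{Lemit}
As $\lambda\to\infty$,
\[
\Big|\int_\R(G_0,\psi)\,dt\Big|=(\pi+o(1))\,h\lambda^{-K}.
\]
\end{lemma}

\begin{proof}
Let $|x|\leq\lambda^{-2}$. Then $A(r(\eta)x)-1$ and its first two derivatives in $\eta$ are $O(N|x|)=O(\lambda^{-1})$. Two integrations by parts in \eqref{psi} give
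\[
\psi(t,x)=e^{-it\omega_0}\hat\chi(t/h)+O\big(\lambda^{-1}\langle t/h\rangle^{-2}\big),\qquad\hat\chi(s)=\int\chi(\eta)e^{-is\eta}\,d\eta.
\]
We have $\zeta(u(0,0))=1$, and the cosine is even. By Taylor's formula and \eqref{reg}, there is $\vartheta\in\R$ such that
\[
\big|\zeta(u(t,x))\cos(\lambda u(t,x))-\cos(\vartheta+\omega_0t)\big|\lesssim|t|+\lambda t^2+\lambda^{-1}.
\]
Now put $t=hs$. Since $\hat\chi$ is a real Schwartz function,
\[
\frac{\lambda^K}h\int_\R(G_0,\psi)\,dt=\int_\R\cos(\vartheta+\omega_0hs)\,e^{i\omega_0hs}\hat\chi(s)\,ds+O(h+\lambda h^2+\lambda^{-1}).
\]
The last integral equals $\pi e^{-i\vartheta}\chi(0)+\pi e^{i\vartheta}\chi(2\omega_0h)$. Finally, $\omega_0h\simeq L\to\infty$ and $\lambda h^2=\lambda^{-3/5}\to0$.
\end{proof}

\begin{lemma}\label{Lfar}
As $\lambda\to\infty$, we have $\int_\R(G_\infty,\psi)\,dt=o(h\lambda^{-K})$.
\end{lemma}

\begin{proof}
Only case (P) needs a proof, so $n\geq3$ and $N=\lambda^{1/2}$. The function $G_\infty$ is supported in $|x|\geq1/2$. There, the bound $|A(y)|\lesssim|y|^{-(n-1)/2}$ and \eqref{psi} give $|\psi|\lesssim N^{-1}$. We use this for $|t|\leq N^{-1}$. For $|t|\geq N^{-1}$ we use \eqref{high} and \eqref{psinorm}. Thus
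\[
\int_\R\sup_{|x|\geq1/2}|\psi(t,x)|\,dt\lesssim N^{-2}+L^{\frac{n+1}2}N^{-n}N^{\frac n2-1}=h\Big(L^{-1}+\lambda^{\frac{8-3n}{20}}\Big)=o(h).
\]
We conclude by \eqref{GL1}.
\end{proof}

\subsection{Estimates for the response of the nonlinearity}

\begin{lemma}\label{Lresp}
We have
\[
\Big|\int_\R(F_1,\psi)\,dt\Big|\lesssim L^{-1/4}h\lambda^{-K}.
\]
\end{lemma}

\begin{proof}
The source $G$ is concentrated at a scale much smaller than the wavelength $N^{-1}$. We therefore measure it after applying
\[
J=(1-N^{-2}\Delta)^{-n}.
\]
The kernel of $J$ has the form $N^nB(Nx)$, with $B$ bounded and exponentially decaying. By \eqref{GL1} and Minkowski's inequality,
\begin{equation}\label{b}
b:=\|JG\|_{L^\infty Y}\lesssim N^{n/2}\lambda^{-K}.
\end{equation}
In case (L) we have also used that $G$ is supported in the unit ball.

Apply Lemma \ref{Lsplit} to $f_1$ with $\Pi=T$. Proposition \ref{Preg} and the chain rule give
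\[
\|\partial_x^\beta V_\nu\|_{L^\infty Z}\lesssim1,\qquad|\beta|\leq2n,
\]
uniformly in $\nu$. In case (L) this follows from the decay of $f_1$. In case (P) each term contains two factors in $L^{12/5}\cap L^\infty$. We claim that
\begin{equation}\label{JV}
\|J(V_\nu v)\|_Y\lesssim\|Jv\|_X.
\end{equation}
Indeed, write $v=J^{-1}v_1$ and $\tilde\partial=N^{-1}\partial_x$. By the Leibniz rule, $V_\nu J^{-1}v_1$ is a linear combination of terms $\tilde\partial^{\alpha}(v_1\tilde\partial^\beta V_\nu)$ with $|\alpha|+|\beta|\leq2n$. The multipliers $J\tilde\partial^\alpha$ satisfy uniform symbol bounds, so \eqref{JV} follows from \eqref{prod}.

Let $a(\mu)=\|J(1-T_\mu)u\|_{L^\infty X}$, which is uniformly bounded. By Lemma \ref{Lsplit} and \eqref{JV},
\begin{equation}\label{F1}
\|J(1-T_\mu)F_1\|_{L^\infty Y}\leq C_k\big(a(\nu)+(\nu/\mu)^k\big),\qquad1\leq\nu\leq\mu,
\end{equation}
for every $k\geq2$. The constant $C_k$ does not depend on $\lambda$, however large $k$ is. This is because the term $(\nu/\mu)^k$ uses only the smoothness of the fixed function $f_1$ and the bound $E$.

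Combining \eqref{st}, \eqref{b} and \eqref{F1}, we get
\[
a(\mu)\leq C_k\mu^{-1}\big(a(\nu)+b+(\nu/\mu)^k\big),\qquad\mu_0\leq\nu\leq\mu.
\]
By Lemma \ref{Liter}, for every $j$,
\begin{equation}\label{anu}
a(\nu)\leq C_j\big(\nu^{-1}N^{n/2}\lambda^{-K}+\nu^{-j}\big),\qquad\nu\geq\mu_0^2.
\end{equation}
Now take $\mu=\delta\lambda/4$ and $\nu=\lambda L^{-1/4}$. Choosing $j$ and $k$ large in terms of $K$, we obtain from \eqref{F1} and \eqref{anu}
\[
\|J(1-T_\mu)F_1\|_{L^\infty Y}\lesssim L^{1/4}N^{n/2}\lambda^{-K-1}.
\]
On the other hand, $\omega_0-2/h>2\mu$ for large $\lambda$, so $T_\mu\psi=0$ by \eqref{psi}. On the support of $\widehat{\psi_0}$, the multiplier $J^{-1}$ agrees with a uniformly bounded symbol. Hence \eqref{decay} and \eqref{psinorm} give $\|J^{-1}\psi\|_{L^1X}\lesssim L^{1/2}N^{-n/2}$. Therefore
\[
\Big|\int_\R(F_1,\psi)\,dt\Big|=\Big|\int_\R\big(J(1-T_\mu)F_1,J^{-1}\psi\big)\,dt\Big|\lesssim L^{3/4}\lambda^{-K-1}=L^{-1/4}h\lambda^{-K}.\qedhere
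\]
\end{proof}

For large $\lambda$, Lemmas \ref{Lemit}--\ref{Lresp} contradict \eqref{balance}. This proves Proposition \ref{Pmain}.

\begin{proof}[Proof of Theorem \ref{T2}]
Let $g$ belong to $\mathcal O(x_0,1/j,j)$ for all $x_0\in\mathbb Q^n$ and all integers $j\geq1$. By Proposition \ref{Pmain}, such $g$ form a residual set. Let $u$ be non-radiating. Its time translates are also non-radiating, so $uu_t=0$ on $\R\times\mathbb Q^n$. By Proposition \ref{Preg}, $u$ is of class $\mathcal C^1$, so $\partial_t(u^2)=0$ everywhere. By continuity, $u$ does not depend on $t$.
\end{proof}

\section{Proof of Theorem \ref{T1}}\label{S6}

\subsection{The set of stationary solutions}

The next lemma is a transversality argument in the spirit of Saut and Temam \cite{ST}.

\begin{lemma}\label{Lcount}
For $g$ in a residual subset of $\G$, the equation with $f=f_0+g$ has at most countably many stationary solutions.
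\end{lemma}

\begin{proof}
Let $\mathcal C_0$ be the separable Banach space of real continuous functions vanishing at infinity. The kernel of $\Lambda^{-2}$ belongs to $W^{1,1}$. So a stationary solution is Lipschitz and, being in $L^2$, it belongs to $\mathcal C_0$. It is a zero of the map
\[
\Psi(g,Q)=Q-\Lambda^{-2}(f_0+g)(\cdot,Q),\qquad\Psi:\G\times\mathcal C_0\to\mathcal C_0,
\]
which is smooth in $Q$. By elliptic regularity, all zeros are smooth functions. We have $D_Q\Psi=I-\Lambda^{-2}V$ with $V=\partial_uf(\cdot,Q)\in\mathcal C_0$, and $\Lambda^{-2}V$ is compact. Call a zero \emph{degenerate} if $D_Q\Psi$ is not invertible. The other zeros are isolated, hence countable. So it suffices to exclude degenerate zeros $Q\neq0$ for a residual set of $g$.

\emph{Step 1.} Let $\Psi(g_0,Q_0)=0$ with $Q_0\neq0$. We claim that $\mathcal C_0$ is spanned by the range of $D_Q\Psi(g_0,Q_0)$ and the functions $\Lambda^{-2}\tilde g(\cdot,Q_0)$, $\tilde g\in\G$. This range is closed and has finite codimension. If the claim fails, a nonzero finite measure $\mathsf m$ annihilates both families. Then $\phi=\Lambda^{-2}\mathsf m\neq0$ solves $\Lambda^2\phi=V\phi$, so it is smooth, and
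\begin{equation}\label{annih}
\int\phi(x)\,\tilde g(x,Q_0(x))\,dx=0\qquad\text{for all }\tilde g\in\G.
\end{equation}
Each of the functions $v=Q_0$ and $v=Q_0(\cdot+\gamma)-Q_0$, with $\gamma\in\Gamma\setminus\{0\}$, is nonzero and satisfies $|\Delta^\sigma v|\leq C|v|$. By Theorem \ref{UCP}, their zero sets are nowhere dense. So there is a point $y$ at which neither $\phi$ nor any of these functions vanishes.

Since $Q_0$ tends to zero at infinity, the values $Q_0(y+\gamma)$ with $\gamma\neq0$ stay at a positive distance from $Q_0(y)$. Let $\tilde g$ be the $\Gamma$-periodization of a nonnegative bump function which is positive at $(y,Q_0(y))$ and has small support. By the uniform continuity of $Q_0$, only points near $y$ contribute to \eqref{annih}. The integral is then nonzero, which proves the claim.

\emph{Step 2.} By Step 1, there are $\tilde g_1,\dots,\tilde g_d\in\G$ such that the operator
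\[
\R^d\times\mathcal C_0\ni(a,v)\mapsto D_Q\Psi(g,Q)v-\sum_ia_i\Lambda^{-2}\tilde g_i(\cdot,Q)
\]
is onto at $(g_0,Q_0)$. It remains onto for $g$ in an open neighbourhood $\mathcal U$ of $g_0$ and $Q$ near a closed ball $\mathcal V$ centred at $Q_0$. Shrinking these sets, we may also assume that
\[
\|D_Q\Psi(g,Q)-D_Q\Psi(g_0,Q_0)\|\leq1/2\qquad\text{on }\mathcal U\times\mathcal V.
\]
Let $\mathcal D$ be the set of $g\in\mathcal U$ which have a degenerate zero in $\mathcal V$.

Suppose that $g_j\to g$ in $\mathcal U$, and that $Q_j\in\mathcal V$ are corresponding zeros. With $V$ as in Step 1, the last bound gives
\[
\|Q_j-Q_l\|_{L^\infty}\leq2\|\Lambda^{-2}V(Q_j-Q_l)\|_{L^\infty}+o(1)\qquad\text{as }j,l\to\infty.
\]
So $Q_j$ has a convergent subsequence, and $\mathcal D$ is closed in $\mathcal U$.

Next fix $g\in\mathcal U$. For $a$ small and $Q$ near $\mathcal V$, the zeros of $(a,Q)\mapsto\Psi(g+\sum a_i\tilde g_i,Q)$ form a smooth manifold of dimension $d$. If $a$ is a regular value of its projection onto $\R^d$, then $g+\sum a_i\tilde g_i\notin\mathcal D$. By Sard's theorem, $\mathcal D$ has empty interior. Thus $\mathcal D$ is nowhere dense.

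Since $\G\times\mathcal C_0$ is separable and metrizable, countably many of the sets $\mathcal U\times\mathcal V$ cover all zeros with $Q\neq0$. The complement of the union of the corresponding sets $\mathcal D$ is the required residual set.
\end{proof}

\subsection{Convergence to a stationary solution}

Let $\G_*$ be the intersection of the residual sets of Theorem \ref{T2} and Lemma \ref{Lcount}. Fix $g\in\G_*$ and a bounded solution $u$ on $[0,\infty)$.

By Lemma \ref{Lcomp}(b) and Theorem \ref{T2}, every sequence $u(t_j,\cdot+\gamma_j)$ with $t_j\to\infty$ and $\gamma_j\in\Gamma$ has a subsequence converging in $L^2_{\mathrm{loc}}$ to a stationary solution. The curve $u(t)$ is continuous and precompact in the metrizable space $L^2_{\mathrm{loc}}$. Its set of limit points as $t\to\infty$ is therefore nonempty and connected. This set is also countable, so it is a single stationary solution $Q$:
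\begin{equation}\label{locconv}
u(t)\to Q\quad\text{in }L^2_{\mathrm{loc}}.
\end{equation}

We now prove (i) in case (P). Let $I_\gamma=\gamma+[0,1]^n$. By Lemma \ref{Lcount}, there are arbitrarily small $\varepsilon>0$ which are not the $L^2(I_0)$ norm of any stationary solution. For such an $\varepsilon$, the compactness property above gives $t_\varepsilon$ such that
\[
\|u(t)\|_{L^2(I_\gamma)}\neq\varepsilon\qquad\text{for all }t\geq t_\varepsilon\text{ and }\gamma\in\Z^n.
\]
By continuity in time, the finite set of $\gamma$ for which this norm exceeds $\varepsilon$ does not depend on $t\geq t_\varepsilon$. On these cubes we use \eqref{locconv}. On the others, both $u(t)$ and $Q$ have norm at most $\varepsilon$. Hence $\sup_\gamma\|u(t)-Q\|_{L^2(I_\gamma)}\to0$. Lemma \ref{Lions} gives convergence in $L^{2+4/n}$, and (i) follows by interpolation with the bounds in $L^2$ and $L^\infty$.

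\subsection{The free wave}

Let $u^{\lin}(t)=-\Lambda^{-1}\operatorname{Im}\big(e^{-it\Lambda}w_+\big)$, with $w_+$ as in Section \ref{S4}. Put
\[
z(t)=w(t)+i\Lambda Q-e^{-it\Lambda}w_+,\qquad\Phi(t)=f(\cdot,u(t))-f(\cdot,Q).
\]
Then $\|z(t)\|_{L^2}$ is bounded and is equivalent to the quantity in (iii). Moreover,
\begin{equation}\label{z}
z_t=-i\Lambda z+\Phi,\qquad e^{it\Lambda}z(t)\rightharpoonup0\quad\text{as }t\to\infty.
\end{equation}
Let $\|\Phi\|_*$ denote $\|\langle x\rangle^{n+3}\Phi\|_{L^2}$ in case (L) and $\|\Phi\|_{L^1\cap L^2}$ in case (P). Then $\|\Phi(t)\|_*$ is bounded and tends to zero. In case (L) this follows from \eqref{locconv} and the decay of $f$. In case (P) it follows from $|\Phi|\lesssim(u^2+Q^2)|u-Q|$ and from (i) with $q=3$.

We use the double Duhamel argument, as in \cite{Tao}. Under the hypothesis of (ii), let $\Theta=(1-S_M)^2$ with any $M>0$. Under the hypothesis of (iii), let $\Theta=I=S_1+(1-S_1)$. In each case, Lemma \ref{Llin} and the $L^2$ bound give $p>2$ such that
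\[
\big|\big(\Phi(s'),\Theta e^{-i(s'-s)\Lambda}\Phi(s)\big)\big|\lesssim\langle s'-s\rangle^{-p}\|\Phi(s')\|_*\|\Phi(s)\|_*.
\]
In $(z(t),\Theta z(t))$ we express the second factor by Duhamel's formula from time $0$. We then express the first factor by Duhamel's formula from $+\infty$, which holds weakly by \eqref{z}. This gives
\[
(z(t),\Theta z(t))=\big(e^{it\Lambda}z(t),\Theta z(0)\big)-\int_0^t\int_t^\infty\big(\Phi(s'),\Theta e^{-i(s'-s)\Lambda}\Phi(s)\big)\,ds'\,ds.
\]
The first term tends to zero by \eqref{z}. Since $p>2$, the second is $O(\sup_{s'\geq t}\|\Phi(s')\|_*)$, which also tends to zero. For $\Theta=I$ this proves (iii).

For (ii), we have shown that $\|(1-S_M)z(t)\|_{L^2}\to0$ for every $M>0$. For $0<s\leq\sigma$,
\[
\|u(t)-Q-u^{\lin}(t)\|_{\dot H^s}\lesssim M^s\|z(t)\|_{L^2}+\|(1-S_M)z(t)\|_{L^2}.
\]
Letting $t\to\infty$ and then $M\to0$, we obtain (ii).

It remains to prove (i) in case (L). Choose $q_0>2$ and a small $s>0$ with $\dot H^s\subset L^{q_0}$. By \eqref{todecay} and density, $u^{\lin}(t)\to0$ in $L^{q_0}$. So (ii) gives $u(t)\to Q$ in $L^{q_0}$, and interpolation gives (i). The proof of Theorem \ref{T1} is complete.\qed

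\begin{proof}[Proof of Corollary \ref{C1}]
Since $H^2\subset L^\infty$, the nonlinearity is Lipschitz from bounded subsets of $H^2$ to $L^2$. So solutions exist locally, conserve \eqref{energy}, and continue as long as $\|w\|_{L^2}$ stays bounded.

In (a), the primitive of $g$ is bounded by an integrable function of $x$. Hence the energy is at least $\frac12\|w\|_{L^2}^2-C$, and Theorem \ref{T1} applies.

In (b) we have $|g|\leq|u|/4$. The energy is at least $\frac38\|w\|_{L^2}^2$ for the negative sign, and at least $\frac38\|w\|_{L^2}^2-C\|w\|_{L^2}^4$ for the positive sign. So the solution is bounded, and in the second case it stays small. Testing the equation for $Q$ against $Q$ gives
\[
\|\Lambda Q\|_{L^2}^2\leq\tfrac14\|Q\|_{L^2}^2\pm\|Q\|_{L^4}^4,
\]
which forces $Q=0$ in both cases.
\end{proof}

\appendix
\section{Auxiliary results}

The first result is the stationary phase estimate; see \cite[Chapter VIII]{Stein}.

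\begin{lemma}[Littman's lemma]\label{Littman}
Let $v\in\mathcal C_c^\infty(\R^n)$, and let $\phi$ be smooth and real with $|\det\nabla^2\phi|\geq c>0$ near the support of $v$. Then
\[
\sup_x\Big|\int e^{ix\cdot\eta-i\tau\phi(\eta)}v(\eta)\,d\eta\Big|\leq C\langle\tau\rangle^{-n/2}.
\]
For amplitudes supported in a fixed compact set, $C$ depends only on $c$ and on finitely many derivatives of $v$ and $\phi$.
\end{lemma}

\begin{theorem}[Unique continuation]\label{UCP}
Let $\sigma\in\{1,2\}$, and let $v\in\mathcal C^\infty(\R^n)$ satisfy $|\Delta^\sigma v|\leq C|v|$. If $v$ vanishes on a nonempty open set, then $v\equiv0$.
\end{theorem}

This is Aronszajn's theorem \cite{Aro}, which also holds for vector-valued functions satisfying $|\Delta\vec v|\leq C|\vec v|$. For $\sigma=2$ it is applied to $\vec v=(v,\Delta v)$.

The next inequality follows by summing the Gagliardo--Nirenberg inequality over the unit cubes $I_\gamma$.

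\begin{lemma}[Lions \cite{Lio}]\label{Lions}
For $v\in H^1(\R^n)$,
\[
\|v\|_{L^{2+4/n}}^{2+4/n}\lesssim\|v\|_{H^1}^2\sup_{\gamma\in\Z^n}\|v\|_{L^2(I_\gamma)}^{4/n}.
\]
\end{lemma}

Finally, we prove the iteration lemma used in Sections \ref{S4} and \ref{S5}.

\begin{lemma}\label{Liter}
Let $j\geq1$ be an integer, $k\geq4j^2$, $b\geq0$ and $C,\mu_0\geq1$. Suppose that $a:[\mu_0,\infty)\to[0,C]$ satisfies
\[
a(\mu)\leq C\mu^{-1}\big(a(\nu)+b+(\nu/\mu)^k\big)\qquad\text{for }\mu_0\leq\nu\leq\mu.
\]
Then $a(\mu)\leq C'(\mu^{-1}b+\mu^{-j})$ for $\mu\geq\mu_0^2$, where $C'$ depends only on $C$ and $j$.
\end{lemma}

\begin{proof}
Put $\nu_i=\mu^{1-i/(4j)}$ for $0\leq i\leq2j$. Then $\nu_i\geq\mu^{1/2}\geq\mu_0$ and $(\nu_{i+1}/\nu_i)^k\leq\mu^{-j}$. Hence
\[
a(\nu_i)\leq C\nu_i^{-1}\big(a(\nu_{i+1})+b+\mu^{-j}\big),\qquad0\leq i<2j.
\]
After $2j$ steps we get $a(\mu)\leq C^{2j}\big(\mu^{-j}a(\nu_{2j})+2j\mu^{-1}(b+\mu^{-j})\big)$, which proves the lemma.
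\end{proof}

\end{document}
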